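# Unboundedness and Undecidability of the Avoidability Index of Patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pattern is a word over variables. Its avoidability index is the least size of an alphabet over which some infinite word contains no instance of it. Whether the index is finite has long been known to be decidable. However, no finite index above 5 was known, and it was open whether the index can be computed. We settle both questions. Every integer $k\ge 2$ is the index of some pattern, and for each fixed $k\geq 2$, deciding whether a pattern is avoidable over $k$ letters is $\Pi^0_1$-complete. We also refute, for every $k\ge2$, Cassaigne's conjecture that a pattern avoidable over $k$ letters is avoided by a morphic word over $k$ letters. The main tool is an expressiveness result: over a suitable class of infinite words, one pattern can express any finite disjunction of systems of word equations and factor constraints. The pattern describes all the asynchronous traversals of the disjuncts.

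## 1 Introduction

**Pattern avoidance.** An infinite word *contains* a pattern $P$ if one of its factors results from substituting non-empty words for the variables of $P$. Otherwise it *avoids* $P$. The pattern is *$k$-avoidable* if some infinite word over $k$ letters avoids it, and the least such $k$ is the *avoidability index* $\mu(P)$. The subject goes back to Thue, who proved $\mu(xx)=3$ and $\mu(xxx)=2$ (see [14, Chapter 3]). Bean, Ehrenfeucht and McNulty [3] and Zimin [24] gave effective characterizations of the patterns of finite index.

**The avoidability index.** Much less is known about the value of the index. It has been determined for patterns with at most three variables [5, 16], and it is at most 3 when every variable occurs at least twice [17]. Baker, McNulty and Taylor [2] found a pattern of index 4, and Clark [6] found one of index 5. To our knowledge, the following questions have remained open.

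1. Are there patterns of arbitrarily large finite index? Is every $k\geq2$ an index?
2. Is it decidable whether a given pattern is $k$-avoidable?
3. Is every $k$-avoidable pattern avoided by a morphic (HD0L) word over $k$ letters?

For the first two, see [7, 14, 11, 10]. Together they form Problem 8 in the list of important open problems drawn up at the 2010 Oberwolfach meeting on combinatorics on words [21]. A positive answer to the third was conjectured by Cassaigne [5] (see also [15, Conjecture 1.1.03.5]). The closest result is due to Ochem and Rosenfeld [18], who found patterns whose binary avoiding words cannot all be described by finitely many morphic words. Each of those patterns is still avoided by some binary morphic word.

**Asynchronous traversals.** Our construction resembles an idea used by Bozzelli, Peron and Sánchez [4] for asynchronous hyperlogics over a single trace. They let several pointers advance independently, use padding to make room for alignment, and then require the pointers to line up. This defines relations that the syntax does not offer, such as equality and addition of positions, and allows the simulation of machines.

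We work with patterns, whose syntax has no equations, disjunctions or constants. To combine several constraints, we pad each of them, place a pointer on each, and introduce one variable for every joint move of the pointers. No theorem of [4] is needed.

**Our contribution.** We answer the three questions as follows.

| Question | Previously | This paper |
|---|---|---|
| Finite values of the index | $2,3,4,5$ occur | every $k\ge2$ occurs (Corollary 4.4) |
| Deciding $k$-avoidability | open for every $k\geq 2$ | $\Pi^0_1$-complete for every $k\ge 2$ (Corollary 4.5) |
| Morphic avoiding words | conjectured to exist | need not exist, for every $k\ge2$ (Theorem 5.2) |

All three answers come from one construction. Given $k\geq 2$ and a machine, it produces a pattern whose index is $k+1$ if the machine halts, and $k$ otherwise.

Several other ingredients have precedents. A disjunction of word equations *with constants* can be turned into one equation [12], although that result does not apply to patterns. Our analysis of a product through commuting elements of a free group is related to Wrochna's work on multiplicative graphs [23]. Bounding the depth of a binary tree by the mistakes of a predictor is an idea of Littlestone [13]. Forcing a hierarchical structure by forbidden patterns goes back to Thue (see also [2, 18]), and running a computation inside such a structure is familiar from tilings [20].

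Section 3 proves the expressiveness result, Section 4 applies it to the index, and Section 5 deals with morphic words. The Appendix gives the full verification of the encoding.

## 2 Preliminaries

We write $[i,j]$ for the set of integers from $i$ to $j$, and put $\Sigma_k=[0,k-1]$. All alphabets are finite. The set of finite factors of an infinite word $W$ is $\mathrm{Fact}(W)$. A factor $x$ is *left special* if $ax,bx\in \mathrm{Fact}(W)$ for two distinct letters $a,b$. The word $W$ is *recurrent* if each of its factors occurs infinitely often. We use three standard facts.

- For every infinite word $W$, there is a recurrent word $W'$ with $\mathrm{Fact}(W')\subseteq \mathrm{Fact}(W)$.
- Two non-empty words commute iff they have the same primitive root.
- In a free group, the centralizer of a non-trivial element is cyclic. Hence commuting non-trivial elements have the same centralizer.

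**Patterns and systems.** A *pattern* is a non-empty finite word over variables. An *assignment* maps variables to non-empty words and is extended to a morphism. A *system* $S$ consists of a finite non-empty set of patterns, called *fragments*, and a finite set of *equations* $s\approx t$ between patterns. An assignment $h$ *satisfies $S$ in $W$* if

- $h(f)\in \mathrm{Fact}(W)$ for each fragment $f$, and
- $h(s)=h(t)\in \mathrm{Fact}(W)$ for each equation $s\approx t$.

If such an $h$ exists, then $W$ *satisfies* $S$. Systems without equations are the *formulas* of [5]. In a *system with constants*, letters may appear alongside variables, and assignments fix them. Systems have no constants unless we say so.

Let $w_S$ be the pattern that lists the fragments of $S$ and both sides of its equations, separated by pairwise distinct fresh variables. Let $S'$ have the single fragment $w_S$ and the same equations as $S$. In a recurrent word, finitely many given factors occur in any prescribed order with non-empty gaps. This gives the following observation.

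**Proposition 2.1.** Every word satisfying $S'$ satisfies $S$, and every recurrent word satisfying $S$ satisfies $S'$.

**Queue machines.** A *queue machine* is a tuple $M=(A,a_0,\delta,H)$. Here $A$ is a finite set of *labels*, $a_0\in A$, $H\subseteq A$, and $\delta:A\times A\to A\times\{0,1\}$ satisfies $\delta(a_0,a_0)\in A\times\{0\}$. The *run* of $M$ is the sequence $(a_j,c_j)_{j\geq0}$ given by $c_0=0$ and
$$(a_{j+1},\;c_{j+1}-c_j)=\delta(a_j,a_{c_j}).$$
Thus each step writes a label and may advance the reading position $c_j$. Note that $c_j<j$ for all $j\geq1$. The machine *halts* if $a_j\in H$ for some $j$. The run is infinite whether or not $M$ halts. The following routine fact is proved in Appendix A.

**Proposition 2.2.** The halting problem for queue machines is $\Sigma^0_1$-hard.

## 3 Expressiveness of a Single Pattern

We show that equations and disjunctions can be eliminated. In one direction the elimination works for all recurrent words. In the other it works for the following class.

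A *predictor* over an alphabet $\Sigma$ is a function $\theta:\Sigma^*\to\Sigma$. A *mistake* of $\theta$ on a word $x$ is a prefix $ya$ of $x$, with $a\in\Sigma$, such that $\theta(y)\neq a$. For $n\geq1$, an infinite word $W$ is *$n$-tame* if

- $W$ has no factor $z^n$ with $z$ non-empty, and
- some predictor makes at most $n$ mistakes on each left special factor of $W$.

An $n$-tame word is also $n'$-tame for every $n'\geq n$.

### 3.1 Results for equations

Let $s,t$ be patterns, let $r=(n+1)(n+2)$, and let $u_1,\dots,u_r$ be fresh variables. The formula $\mathrm{Eq}_n(s,t)$ has the fragments
$$e_1u_1e_2u_2\cdots e_ru_r\qquad\text{for all }e_1,\dots,e_r\in\{s,t\}.$$
It asks that $s$ and $t$ be independently exchangeable at $r$ places of one factor.

**Lemma 3.1.** Let $W$ be an infinite word.

1. If $W$ is recurrent and $h(s)=h(t)\in \mathrm{Fact}(W)$, then $h$ can be extended to $u_1,\dots,u_r$ so as to satisfy $\mathrm{Eq}_n(s,t)$ in $W$.
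2. If $W$ is $n$-tame and $h$ satisfies $\mathrm{Eq}_n(s,t)$ in $W$, then $h(s)=h(t)\in \mathrm{Fact}(W)$.

*Proof.* For (1), take $r+1$ occurrences of $h(s)$ separated by non-empty gaps, and assign the gaps to $u_1,\dots,u_r$.

For (2), identify $s,t,u_i$ with their images. Clearly $s$ and $t$ are factors of $W$. Suppose that $s\ne t$ and, by symmetry, that $|s|\le|t|$. Divide $[1,r]$ into $n+2$ groups of $n+1$ consecutive indices. A *filling* of the group $[i,i+n]$ is a word $e_iu_i\cdots e_{i+n}u_{i+n}$ with all $e_j\in\{s,t\}$.

We claim that each group has two distinct fillings of the same length. This is immediate if $|s|=|t|$. If $|s|<|t|$ and the claim fails for $[i,i+n]$, then $su_jt=tu_js$ for every $j\in[i,i+n-1]$. Hence $t=ds$ for a non-empty word $d$, and $(su_j)d=d(su_j)$. So these $n$ words $su_j$ are powers of the primitive root of $d$. Their concatenation is a factor of $W$ containing an $n$-th power, which is impossible.

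Fix two such fillings for each group. Let $z$ be the longest common suffix of the two fillings of the first group. It is preceded by different letters in the two fillings. Hence $zx_1\cdots x_{n+1}$ is left special for all fillings $x_1,\dots,x_{n+1}$ of the remaining groups.

Given any predictor, choose $x_1,\dots,x_{n+1}$ in this order. At the first position where the two candidates for $x_i$ differ, the predictor is wrong for at least one of them, and we choose that one. This forces $n+1$ mistakes on a left special factor, contradicting tameness. ∎

### 3.2 Results for disjunctions

**Theorem 3.2.** Given $n\geq1$ and systems $S_1,\dots,S_m$ with $m\geq 1$, one can compute a pattern $P$ such that:

1. every recurrent word that satisfies some $S_i$ contains $P$;
2. every $n$-tame word that contains $P$ satisfies some $S_i$.

*Proof.* By Proposition 2.1, we may assume that $S_i$ has a single fragment $w_i$ and that the sides of its equations are factors of $w_i$. Using fresh variables $z,y_0,\dots,y_n$, we pad $w_i$ to
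$$v_i=y_0\,z\,y_1\,z\cdots y_n\,z\,w_i .$$
For $0\le a<b\le|v_i|$, let $v_i[a,b]$ be the factor consisting of the symbols number $a+1,\dots,b$ of $v_i$.

A *pointer tuple* is an element $p$ of $\prod_i[0,|v_i|]$. We write $p<p'$ if $p_i<p'_i$ for *all* $i$, and we write $\bar a$ for $(a,\dots,a)$. We introduce a variable $\langle x_1,\dots,x_m\rangle$ for every tuple in which each $x_i$ is a non-empty factor of $v_i$. For $p<p'$, put
$$X(p,p')=\langle v_1[p_1,p'_1],\dots,v_m[p_m,p'_m]\rangle .$$
This variable depends only on the factors traversed, and not on where they occur.

The *product system* $S$ has each of the new variables as a fragment, and it has the following equations:

- $X(p,p')X(p',p'')\approx X(p,p'')$ whenever $p<p'<p''$;
- $\langle x_1,\dots,x_m\rangle\approx\langle x'_1,\dots,x'_m\rangle$ whenever, for some $i$, the equation $x_i\approx x'_i$ belongs to $S_i$ and $x_j=x'_j$ for all $j\ne i$.

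**Claim 1.** A recurrent word $W$ that satisfies some $S_i$ satisfies $S$.

Let $g$ satisfy $S_i$ in $W$. By recurrence, there is a letter $a$ such that $a\,g(w_i)$ occurs infinitely often. Hence we can extend $g$, with $g(z)=a$, so that $g(v_i)\in \mathrm{Fact}(W)$. The assignment $\langle x_1,\dots,x_m\rangle\mapsto g(x_i)$ then satisfies $S$. In particular, an equation coming from $S_j$ with $j\neq i$ holds because its two sides have the same $i$-th component.

**Claim 2.** A word $W$ without $n$-th powers that satisfies $S$ satisfies some $S_i$.

Let $h$ satisfy $S$ in $W$. We work in the free group over the alphabet of $W$. For arbitrary $p,p'>\bar0$, define
$$\gamma(p,p')=h(X(\bar0,p))^{-1}\,h(X(\bar0,p')).$$
Then $\gamma(p,p')\gamma(p',p'')=\gamma(p,p'')$. Moreover, the equations of $S$ give $\gamma(p,p')=h(X(p,p'))$ when $p<p'$.

Call $p$ *anchored* if all its components lie in $\{2,4,\dots,2n+2\}$, that is, if each pointer stands just after an occurrence of $z$. We observe the following.

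> $(*)$ Let $p$ be anchored, and let $p'$ result from $p$ by replacing $p_i$ with some $a\geq p_i$. Then $\gamma(p,p')$ depends only on $i$, $p_i$ and $a$.

Indeed, the tuple $o=p-\bar 1$ satisfies $\bar 0<o$, $o<p$ and $o<p'$. Therefore
$$\gamma(p,p')=\gamma(o,p)^{-1}\gamma(o,p')=h(\langle z,\dots,z\rangle)^{-1}\,h(\langle z,\dots,v_i[p_i-1,a],\dots,z\rangle).$$

For $t\in[1,n]$, let $\alpha_{i,t}$ be the value given by $(*)$ for moving pointer $i$ from $2t$ to $2t+2$. Two different pointers can be moved in either order, so $\alpha_{i,t}$ and $\alpha_{j,t'}$ commute whenever $i\ne j$. Moving all the pointers in turn gives
$$\beta_t:=\alpha_{1,t}\cdots\alpha_{m,t}=h\big(X(\overline{2t},\overline{2t+2})\big).$$
Thus each $\beta_t$ is a non-empty word, and $\beta_1\cdots\beta_n=h(X(\bar2,\overline{2n+2}))$ is a factor of $W$.

Suppose that $\alpha_{i,t}\neq1$ and $\alpha_{j,t'}\neq1$ for some $i\ne j$. These two elements have the same cyclic centralizer. Every $\alpha_{l,t''}$ commutes with at least one of them, and so lies in this cyclic group. Hence the words $\beta_1,\dots,\beta_n$ commute pairwise, and their concatenation contains an $n$-th power. This is a contradiction. So there is an $i$ such that $\alpha_{j,t}=1$ for all $j\ne i$ and all $t$.

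For $a\in[2,|v_i|]$, let $p^a$ and $\tilde p^a$ be the tuples with $i$-th component $a$ whose other components are all $2$ and all $4$, respectively. We have $\gamma(p^2,\tilde p^2)=\prod_{j\ne i}\alpha_{j,1}=1$. By $(*)$, we also have $\gamma(p^2,p^a)=\gamma(\tilde p^2,\tilde p^a)$. It follows that $\gamma(p^a,\tilde p^a)=1$ for every $a$.

For a non-empty factor $x$ of $w_i$, define
$$g(x)=h(\langle y_1z,\dots,x,\dots,y_1z\rangle),$$
with $x$ in component $i$. Whenever $x=v_i[a,b]$ with $a\geq2$, we obtain
$$g(x)=\gamma(p^a,\tilde p^b)=\gamma(p^a,p^b).$$
Hence $g(xx')=g(x)g(x')$ whenever $x,x'$ are non-empty and $xx'$ is a factor of $w_i$. So $g$ agrees with the morphism defined by its values on single variables. All values of $g$ are non-empty factors of $W$, and the equations of $S_i$ hold by the second family of equations of $S$. Thus $g$ satisfies $S_i$, which proves Claim 2.

Finally, replace each equation $s\approx t$ of $S$ by the fragments of $\mathrm{Eq}_n(s,t)$, using new auxiliary variables each time. Let $F$ be the resulting formula, and put $P=w_F$. Assertion (1) follows from Claim 1, Lemma 3.1(1) and Proposition 2.1. Assertion (2) follows from Proposition 2.1, Lemma 3.1(2) and Claim 2. ∎

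## 4 Advances on the Avoidability Index

We first encode the run of a queue machine by a tame word over $k$ letters. We then use Theorem 3.2 to forbid, with one pattern, every departure from this encoding.

### 4.1 Encoding runs by tame words

Fix $k\ge2$ and a queue machine $M$ with run $(a_j,c_j)_{j\ge0}$. Let $q=k+5$ and
$$\Delta=\{\circ\}\cup\{i_a\mid i\in[1,q],\ a\in A\}.$$
We call $i$ the *number* of the letter $i_a$. For $a\in A$, put
$$T_a(x,y)=x\;1_a\;x\;2_a\;y\;3_a\;x\;4_a\;x\cdots q_a\;x .$$
The *blocks* are the words
$$B_0=\circ,\qquad B_{j+1}=T_{a_j}(B_j,B_{c_j}).$$
So $B_{j+1}$ records the label $a_j$, and it records the reading position $c_j$ by a copy of the block $B_{c_j}$. Each block is a proper prefix of the next one. Let $\Omega$ be their limit.

Next we pass to the alphabet $\Sigma_k$. For $e\in\Delta$, define the *codeword*
$$\varphi(e)=\prod_{r=1}^{k^2+2}0^{m(e,r,0)}\,1^{m(e,r,1)}\cdots(k-1)^{m(e,r,k-1)},$$
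where all the exponents $m(e,r,b)$ are pairwise distinct primes. Let $\ell$ be the greatest length of a codeword, and put
$$G=\varphi(\Omega),\qquad K=3\ell(2q+1)^2 .$$
Both $\varphi$ and $K$ can be computed from $k$ and $A$.

A *closed run of $b$* is a word $ab^mc$, where $m\geq1$ and $a,b,c$ are letters with $a\ne b\ne c$. Codewords begin with $0$ and end with $k-1$, so their runs do not merge in $G$. We therefore have the following property.

> **Synchronization.** For any occurrence of a closed run $ab^mc$ in $G$, the exponent $m$ determines the letter $b$, the codeword in which this $b^m$ lies, and its offset in that codeword.

The next proposition holds whether or not $M$ halts. Its last item will let us use variables in place of constants. The proof is in Appendix B.2.

**Proposition 4.1.**

1. Every factor of $G$ of length $K$ has $\varphi(B_1)$ as a factor.
2. $G$ is $K$-tame.
3. Let $w$ be a pattern with at most $k$ variables and $|w|\ge K^k$. If $h(w)\in \mathrm{Fact}(G)$, then $w$ has exactly $k$ variables, and $h$ maps them bijectively onto the letters of $\Sigma_k$.

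In $\Omega$, each occurrence of $B_{j+1}$ either lies inside an occurrence of $B_{j+2}$ or is followed, after one letter, by such an occurrence. A violation of this rule is witnessed by boundedly many mismatches, which systems with constants can describe uniformly in $j$. This leads to the following result, proved in Appendix B.3.

**Proposition 4.2.** From $k$ and $M$, one can compute a finite set $\mathcal T$ of systems with constants in $\Sigma_k$ such that:

1. if $M$ does not halt, then $G$ satisfies no system in $\mathcal T$;
2. if a recurrent word $W$ over $\Sigma_k$ has the factor $\varphi(B_1)$ and satisfies no system in $\mathcal T$, then $\mathrm{Fact}(G)\subseteq \mathrm{Fact}(W)$ and $M$ does not halt.

### 4.2 Results for the index

**Theorem 4.3.** Given $k\ge2$ and a queue machine $M$, one can compute a pattern $P_{k,M}$ such that
$$\mu(P_{k,M})=\begin{cases}k&\text{if $M$ does not halt,}\\ k+1&\text{if $M$ halts.}\end{cases}$$
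Moreover, if an infinite word $W$ over $\Sigma_k$ avoids $P_{k,M}$, then $\mathrm{Fact}(G)\subseteq \mathrm{Fact}(W)$ after a permutation of the letters of $W$.

*Proof.* Let $G,K,\varphi,\mathcal T$ be as above. Let $G^+$ and $K^+$ be the word and the constant obtained from $M$ with $k+1$ in place of $k$. Put $n=\max(K,K^+)$ and $N=n^{k+1}$. Both $G$ and $G^+$ are $n$-tame.

Call a word $w\in\Sigma_k^N$ *good* if it has the factor $\varphi(B_1)$. Consider the following finite list of systems, in which *the letters of $\Sigma_k$ are read as variables*:

- (i) for each $w\in\Sigma_k^N$ that no permutation of the letters makes good, the system with the single fragment $w$;
- (ii) for each good $w$ and each $S\in\mathcal T$, the system $S$ with the additional fragment $w$.

Let $P=P_{k,M}$ be the pattern that Theorem 3.2 gives for $n$ and this list.

*The word $G^+$ avoids $P$.* Each listed system has a fragment of length $N$ with at most $k$ variables. By Proposition 4.1(3) for $k+1$, the word $G^+$ satisfies none of them. By Theorem 3.2(2), it avoids $P$. Hence $\mu(P)\le k+1$.

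*If $M$ does not halt, then $G$ avoids $P$.* Otherwise, by Theorem 3.2(2), some $h$ satisfies a listed system in $G$. Let $w\in\Sigma_k^N$ be the word used to define this system. By Proposition 4.1(3), $h$ restricts to a permutation of $\Sigma_k$. By Proposition 4.1(1), $h(w)$ is good. So the system is of type (ii), $w$ itself is good, and $h(\varphi(B_1))\in \mathrm{Fact}(G)$.

Now $\varphi(B_1)$ contains a closed run of every letter, and in $G$ the exponent of a closed run determines its letter. Hence $h$ is the identity on $\Sigma_k$. Thus $G$ satisfies a system of $\mathcal T$ with its constants, contrary to Proposition 4.2(1).

*If an infinite word $W$ over $\Sigma_k$ avoids $P$, then $M$ does not halt and, up to a permutation, $\mathrm{Fact}(G)\subseteq \mathrm{Fact}(W)$.* We may assume that $W$ is recurrent. By Theorem 3.2(1), it satisfies no listed system, and this remains true after permuting its letters. Take a factor $w$ of $W$ of length $N$. Since $W$ satisfies no system of type (i), we can permute the letters so that $w$ is good. If $W$ then satisfied some $S\in\mathcal T$, it would satisfy the corresponding system of type (ii), with each letter assigned to itself. So Proposition 4.2(2) applies and gives the assertion.

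In particular, such a word $W$ uses all $k$ letters, so $\mu(P)\geq k$. The three assertions together prove the theorem. ∎

Taking a machine with $H=\emptyset$, we obtain the answer to the first question.

**Corollary 4.4.** Every integer $k\ge2$ is the avoidability index of a pattern, and such a pattern can be computed from $k$.

By König's lemma, a pattern is $k$-avoidable iff it is avoided by words of every finite length over $\Sigma_k$. This is a $\Pi^0_1$ condition. Proposition 2.2 and Theorem 4.3 now answer the second question.

**Corollary 4.5.** For each fixed $k\ge2$, deciding whether a pattern is $k$-avoidable is $\Pi^0_1$-complete. Hardness holds even for patterns whose index is promised to be $k$ or $k+1$. In particular, the avoidability index is not computable.

## 5 Arbitrary vs Morphic Avoiding Words

An infinite word is *morphic* if it has the form $\psi(\sigma^\omega(a))$, where $\psi,\sigma$ are morphisms and $\sigma^\omega(a)$ is the infinite fixed point obtained by iterating $\sigma$ on a letter $a$. An infinite word has *bounded powers* if it has no $n$-th power for some $n$. It is *linearly recurrent* if, for some $C$ and all $m\geq1$, each of its factors of length $Cm$ contains all its factors of length $m$.

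We use the following published results.

- **(F1)** Every morphic word can be written as $\psi(\sigma^\omega(a))$ with $\sigma$ non-erasing and $\psi$ letter-to-letter (Cobham; see [1, Chapter 7]).
- **(F2)** Call a letter $b$ *growing* for $\sigma$ if $|\sigma^t(b)|\to\infty$. Let $\sigma$ be non-erasing. If $\sigma^\omega(a)$ has arbitrarily long factors without growing letters, then it does not have bounded powers [9]. Otherwise, it is the image under a non-erasing morphism of a word $\tau^\omega(b)$, where all letters are growing for $\tau$ [19, Theorem 4.1 and its proof].
- **(F3)** A fixed point $\tau^\omega(b)$ of a primitive morphism is linearly recurrent [8]. Here *primitive* means that some power of $\tau$ maps each letter to a word containing all letters.

**Lemma 5.1.** If $W$ is morphic and has bounded powers, then there is a linearly recurrent infinite word $W'$ with $\mathrm{Fact}(W')\subseteq \mathrm{Fact}(W)$.

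*Proof.* Write $W$ as in (F1). Then $\sigma^\omega(a)$ also has bounded powers. By (F2), $W=\chi(\tau^\omega(b))$, where $\chi$ is non-erasing and all letters are growing for $\tau$. We may assume that all letters occur in $\tau^\omega(b)$.

Replacing $\tau$ by a power, we may also assume that, for each letter $e$, the words $\tau(e)$ and $\tau^2(e)$ have the same set of letters $\Gamma_e$. Choose $\Gamma=\Gamma_e$ minimal for inclusion. Then $\Gamma_{e'}=\Gamma$ for all $e'\in\Gamma$, so $\tau$ restricts to a primitive morphism on $\Gamma$. Some power of this restriction generates an infinite fixed point $V$, which is linearly recurrent by (F3).

Put $W'=\chi(V)$, so that $\mathrm{Fact}(W')\subseteq \mathrm{Fact}(W)$. Each factor of $W'$ of length $m$ lies in the image of a factor of $V$ of length $m$. Each factor of $W'$ of length $(Cm+2)\max_e|\chi(e)|$ contains the image of a factor of $V$ of length $Cm$. Hence $W'$ is linearly recurrent. ∎

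**Theorem 5.2.** For every $k\ge2$, there is a $k$-avoidable pattern that is avoided by no morphic word and by no linearly recurrent word over $k$ letters.

*Proof.* Let $M$ have $A=\{0,1\}$, $a_0=0$, $H=\emptyset$ and $\delta(a,b)=(1-a,a)$. Its run is $a_j=j\bmod 2$ and $c_j=\lfloor j/2\rfloor$. By Theorem 4.3, the pattern $P=P_{k,M}$ is $k$-avoidable. A word avoiding $P$ has no $|P|$-th power. By Lemma 5.1, it therefore suffices to rule out a linearly recurrent word $W$ over $\Sigma_k$ that avoids $P$.

By Theorem 4.3, we may assume that $\mathrm{Fact}(G)\subseteq \mathrm{Fact}(W)$. For each $c$, the word $\varphi(2_0\,B_c\,3_0)$ is a factor of $\varphi(B_{2c+1})$, and its length is at most $3\ell|B_c|$. On the other hand, $|\varphi(B_{2c})|\geq 2^c|B_c|$. For large $c$, linear recurrence thus forces $\varphi(2_0B_c3_0)$ to occur in $\varphi(B_{2c})$. By synchronization, $2_0B_c3_0$ occurs in $B_{2c}$.

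Lemma B.1(1) shows that this is possible only if $c_j=c$ for some $j<2c$. This contradicts $c_j=\lfloor j/2\rfloor$. ∎

## 6 Conclusions

We leave two questions open. The first concerns size. Our patterns are very large, and we have not tried to optimize them. It would be interesting to know how the least number of variables in a pattern of index $k$ grows with $k$, and to find a small pattern of index 6.

The second concerns patterns in which every variable occurs at least twice. Their index is 2 or 3 [17]. Our construction joins fragments by variables that occur only once, so it does not tell whether these two cases can be distinguished by an algorithm.

# Appendix

## A Proof of Proposition 2.2

Consider deterministic programs with one initially empty queue and three kinds of instructions:

- append a given symbol and jump;
- remove the first symbol and jump according to its value;
- stop.

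Such programs effectively simulate Turing machines [22]. The program first writes the initial configuration with an end marker, and then rotates the configuration through the queue once per simulated step. So their halting problem is $\Sigma^0_1$-hard. We may assume that the first instruction appends a symbol and that no removal is attempted on an empty queue.

Given a program, take as labels the pairs $(s,\eta)$, where $s$ is an instruction and $\eta$ is a queue symbol or a new padding symbol $\square$. Let $a_0=(s_0,\square)$, where $s_0$ is the first instruction. Let $H$ consist of the labels whose instruction is "stop". Define $\delta((s,\eta),(s',\eta'))$ to be

- $((t,\zeta),0)$, if $s$ appends $\zeta$ and jumps to $t$;
- $((s,\square),1)$, if $s$ is a removal and $\eta'=\square$;
- $((t,\square),1)$, if $s$ is a removal, $\eta'\ne\square$, and $s$ jumps to $t$ on reading $\eta'$;
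- $((s,\square),0)$, if $s$ is "stop".

By induction, the first component of $a_j$ is the current instruction, and the second components of $a_{c_j},\dots,a_j$ spell the current queue once $\square$ is deleted. A removal from a non-empty queue is completed after finitely many padding symbols have been skipped. Hence the queue machine halts iff the program stops. ∎

## B Proofs from Section 4

### B.1 The structure of $\Omega$

Unfolding the definition of the blocks organizes $\Omega$ into a tree of occurrences of blocks, which we call *nodes*. A node of *level* $j+1$ is an occurrence of $B_{j+1}$. It has $q+1$ children. The third child has level $c_j$, and the others have level $j$. Between the children stand $q$ *separators*, to which we give *level* $j$.

In $\Omega$, occurrences of $\circ$ and separators alternate, and each separator is a separator of exactly one node. For a separator $p$, let $\Omega_p$ be the suffix of $\Omega$ that starts just after $p$. Let $D(p)$ be the shortest prefix of $\Omega_p$ that is not a prefix of $\Omega$. Items (1) and (3) below show that it exists.

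**Lemma B.1.**

1. Let $p$ be a separator of level $j$ carrying $i_a$, with $i<q$. Then $a=a_j$ and $D(p)=B_r\,(i+1)_a$, where $r=c_j$ if $i=2$, and $r=j$ otherwise. This word ends at the next separator of the same node.
2. Every occurrence of $B_j$ in $\Omega$ is a node of level $j$.
3. If $p$ is a separator of level $j$, then $B_{j+1}$ is not a prefix of $\Omega_p$.
4. If $T_a(x,y)\in \mathrm{Fact}(\Omega)$, then $x=B_j$ and $a=a_j$ for some $j$. If in addition $y$ is a block, then $y=B_{c_j}$.
5. For each $j\ge1$, we can write $\Omega=B_jt_1B_jt_2\cdots$ with $|t_i|\le|B_j|$ for all $i$.

*Proof.* (1) By construction, $p$ is followed by $B_r(i+1)_a$. The prefix $B_r$ of $\Omega$ is followed by a letter with number 1.

(2) The case of $B_0$ is clear. In an occurrence of $B_{j+1}=T_a(B_j,B_{c_j})$, let $p$ be the position of the displayed letter $3_a$. Then $D(p)=B_j4_a$, so $p$ has level $j$ by (1). Hence $p$ is the third separator of a node of level $j+1$. It has the same offset in that node as in the given occurrence, so the two coincide.

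(3) If the number of $p$ is less than $q$, apply (1). Otherwise, $p$ is followed by the last child $B_j$ of its node, and then by a separator of a proper ancestor of that node. This separator has level greater than $j$. If $\Omega_p$ began with $B_{j+1}$, it would have level $j$ by (2).

(4) Let $p,p'$ be the positions of the displayed letters $3_a$ and $4_a$ in an occurrence of $T_a(x,y)$. Both are followed by $x$. If $x$ were not a prefix of $\Omega$, then $D(p)=D(p')$. But by (1) these words end with different letters. So $x$ is a prefix of $\Omega$.

At least one of $x4_a$ and $x5_a$ is not a prefix of $\Omega$, and it then equals $D(p)$ or $D(p')$, respectively. By (1), $x=B_j$ and $a=a_j$ for some $j$. The displayed $1_a$ is followed by $B_j2_a$. So by (1), both it and the displayed $2_a$ have level $j$. If $y$ is a block, then $y3_a$ is the value of $D$ at the displayed $2_a$, whence $y=B_{c_j}$.

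(5) By induction on $l\geq j$, the block $B_l$ has the form $B_jt_1B_j\cdots t_rB_j$ with $r\geq0$. Here each $t_i$ is a single letter or a word $2_aB_c3_a$ with $c<j$. Each such word has length at most $|B_j|$. Since each block is a prefix of the next, these decompositions extend to $\Omega$. ∎

**Lemma B.2.** Some predictor makes at most two mistakes on each left special factor of $\Omega$.

*Proof.* Call a word a *deviation* if it is not a prefix of $\Omega$ but all its proper prefixes are. Each word $x$ factors uniquely as $D_1\cdots D_r z$, where the $D_i$ are deviations and $z$ is a prefix of $\Omega$. Put $\mathrm{dev}(x)=r$, and let $\theta(x)$ be the letter that follows the prefix $z$ in $\Omega$. This predictor makes exactly $\mathrm{dev}(x)$ mistakes on $x$.

**Claim.** Let $p,p'$ be separators with the same number and with levels $j<j'$. Every common prefix $x$ of $\Omega_p$ and $\Omega_{p'}$ has $\mathrm{dev}(x)\le1$.

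If the number is not 2, then $\Omega_{p'}$ begins with $B_{j'}$, and hence with $B_{j+1}$. By Lemma B.1(3), $\Omega_p$ does not begin with $B_{j+1}$. So $x$ is a prefix of $B_{j+1}$, and $\mathrm{dev}(x)=0$.

If the number is 2 and $\mathrm{dev}(x)>0$, then $x=Dx'$ with $D=D(p)=D(p')$. By Lemma B.1(1), the word $x'$ follows two separators with number 3 and levels $j,j'$. So $\mathrm{dev}(x')=0$ by the first case. This proves the claim.

Now let $x$ be non-empty and left special, preceded by distinct letters at positions $p$ and $p'$. By alternation, both positions are separators. If they have the same number, then their labels differ. Hence their levels differ, and the claim applies.

Otherwise we may assume that the number of $p$ is less than $q$. If $\mathrm{dev}(x)>0$, write $x=D(p)x'$. Let $s,s'$ be the positions of the last letter of $D(p)$ in the two occurrences of $x$. They carry the same letter, and $s$ is a separator of the same node as $p$. If $s$ and $s'$ had the same level, they would have the same offset in two occurrences of the same block. Then $p$ and $p'$ would carry the same letter, which is false. So their levels differ, and the claim gives $\mathrm{dev}(x')\le1$. Hence $\mathrm{dev}(x)\le2$. ∎

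### B.2 Proof of Proposition 4.1

No codeword is a prefix of another, since their first runs have different lengths. Every codeword contains a closed run. So, by synchronization, every occurrence of a codeword in $G$ is *aligned*, meaning that it is the image of an occurrence of the corresponding letter in $\Omega$.

We start with the following fact.

**Claim.** Let $L\ge1$, and let $j$ be least with $|B_j|\ge L$. Every factor of $G$ of length at least $KL$ has $\varphi(B_{j+1})$ as a factor.

Indeed, $|B_0|=1$ and $|B_{i+1}|\le(2q+1)|B_i|$ for all $i$. So $|B_{j+1}|\le(2q+1)^2L$. By Lemma B.1(5), every factor of $G$ of length $3\ell|B_{j+1}|\le KL$ contains $\varphi(B_{j+1})$.

**Proof of (1).** Apply the claim with $L=1$.

**Proof of (2).** Suppose that $z^K$ is a factor of $G$, with $z$ non-empty. By the claim with $L=|z|$, it contains both $\varphi(B_j)\varphi(1_a)$ and $\varphi(B_j)\varphi(2_a)$, where $a=a_j$ and $|\varphi(B_j)|\ge|z|$. In a word with period $|z|$, any $|z|$ consecutive letters determine the letters that follow. So one of $\varphi(1_a)$ and $\varphi(2_a)$ is a prefix of the other, a contradiction.

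Let $\theta$ be the predictor of Lemma B.2. We define a predictor $\theta'$ over $\Sigma_k$. Suppose its input has the form $(k-1)^m\varphi(y)y'$, where $m\ge1$ and $y'$ is a proper prefix of the codeword $\varphi(\theta(y))$. Then $\theta'$ outputs the next letter of that codeword. On other inputs it outputs 0. This is well defined, because codewords start with 0 and form a prefix code.

Let $x$ be left special in $G$. If $x$ has at most two runs, then $|x|\le2\ell$, so there are at most $2\ell$ mistakes. Otherwise, the second run of $x$ is closed within $x$. It must be the first run of a codeword. If it were not, synchronization would determine the full length of the preceding run. As the letters of successive runs of $G$ follow a fixed cyclic order, this would determine the letter preceding $x$.

Hence $x=(k-1)^m\varphi(x_0)x'$, where $1\le m\le\ell$ and $x'$ is a proper prefix of a codeword. The letter preceding an occurrence of $x$ is determined by the codeword that ends with this $(k-1)^m$. So $x_0$ is left special in $\Omega$.

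Now $\theta'$ can be wrong only in the first run of $x$, in $x'$, and in the at most two codewords of $\varphi(x_0)$ on which $\theta$ is wrong. This gives at most $4\ell\le K$ mistakes.

**Proof of (3).** First, $w$ has a non-empty factor $w'$ in which every variable that occurs does so at least $K$ times. This follows by induction on the bound $k$ on the number of variables, the case of one variable being clear. If some variable of $w$ occurs fewer than $K$ times, then deleting its occurrences leaves at most $K$ factors of total length greater than $K^k-K$. One of them has length at least $K^{k-1}$ and at most $k-1$ variables.

Let $Y$ be the set of images under $h$ of the variables of $w'$, so that $|Y|\le k$. Let $L$ be the greatest length of a word in $Y$. Fix an occurrence of $h(w')$ in $G$. It is divided into *pieces*, one for each symbol of $w'$, and each piece is an occurrence of a word in $Y$.

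Since $|h(w')|\ge KL$, the claim gives an occurrence of $\varphi(B_{j+1})$ inside it, with $|B_j|\ge L$. Put $a=a_j$. For $i\in[4,q-1]$, let $C_i$ be the occurrence of $\varphi(i_a)$ that codes the $i$-th separator of this block. It has $\varphi(B_j)$ on both sides.

Say that $y\in Y$ *covers* $i$ if some piece equal to $y$ contains a closed run that lies inside $C_i$. Since $|y|\le L$, such a piece lies within $C_i$ and its two neighbouring copies of $\varphi(B_j)$.

We show that a word $y$ covers at most one $i$. Suppose that it covers both $i$ and $i'\ne i$, through closed runs $\rho$ and $\rho'$. These have different exponents, and we may assume that $\rho$ comes first in $y$. By synchronization, in every occurrence of $y$ in $G$ they lie in aligned occurrences of $\varphi(i_a)$ and $\varphi(i'_a)$, at fixed offsets. So the part of $y$ between these two codewords is a fixed word $\varphi(x)$.

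The piece covering $i$ shows that $x$ is a prefix of $B_j$, and hence of $\Omega$. The piece covering $i'$ shows that $i_ax$ is a suffix of $B_j$. Consider this suffix in the prefix $B_j$ of $\Omega$, and let $p$ be the position of its first letter. The node of which $p$ is a separator lies within this $B_j$. Since $i<q$, Lemma B.1(1) shows that $D(p)$ is a prefix of $x$. This is impossible, because $x$ is a prefix of $\Omega$.

There are $q-4=k+1$ values of $i$, so one of them is covered by no word of $Y$. Fix this $i$ and a letter $b\in\Sigma_k$. The codeword $C_i$ contains at least $k^2+1$ closed runs $b'b^mb''$, with pairwise distinct exponents $m$. For each of them, the letters $b'$ and $b''$ lie in different pieces.

Suppose that $Y$ contains no power of $b$. Then these two pieces are adjacent. So $m$ is the number of trailing $b$'s of one word of $Y$ plus the number of leading $b$'s of one word of $Y$. This allows at most $k^2$ values of $m$, a contradiction.

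Thus $Y$ contains a power $b^{m_b}$ of each letter $b$. As $|Y|\le k$, it contains nothing else. Then $m_b$ divides the exponent of every closed run of $b$ in $C_i$. These exponents are distinct primes, so $m_b=1$. Hence $Y=\Sigma_k$. It follows that $w'$ has $k$ variables, which must be all the variables of $w$, and that $h$ maps them bijectively onto $\Sigma_k$. ∎

### B.3 Proof of Proposition 4.2

Let $\widehat T_a(x,y)$ be obtained from $T_a(x,y)$ by replacing each displayed letter $i_a$ with its codeword. Put $\widehat B_j=\varphi(B_j)$, so that $\widehat B_{j+1}=\widehat T_{a_j}(\widehat B_j,\widehat B_{c_j})$.

**Construction of $\mathcal T$.** Let $a,b,e\in A$, and let $\delta(a,b)=(a',d)$. With variables $x,y,z,z'$, define
$$U=\widehat T_a(x,y),\qquad V=\widehat T_b(y,z),\qquad Z=\widehat T_e(z,z'),$$
$$U'=\begin{cases}\widehat T_{a'}(U,y)&\text{if }d=0,\\ \widehat T_{a'}(U,V)&\text{if }d=1.\end{cases}$$
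The *admissible contexts* are the following pairs $(\lambda,\rho)$ of words over variables and constants:

- the $q$ pairs with $U'=\lambda U\rho$ that correspond to the $q$ places of the first argument of $\widehat T_{a'}$;
- the pairs $(\varepsilon,\varphi(3_f)U')$, for $f\in A$.

In both cases, $U'$ is a factor of $\lambda U\rho$.

Two words are *prefix-incomparable* if neither is a prefix of the other, and *suffix-incomparable* is defined symmetrically. The condition $\mathrm{Bad}_{a,b,e}$ says that there are non-empty values of $x,y,z,z',u,v$ such that:

- $uUv$, $V$ and $Z$ are factors; and
- for every admissible $(\lambda,\rho)$, either $u$ and $\lambda$ are suffix-incomparable, or $v$ and $\rho$ are prefix-incomparable.

Over $\Sigma_k$, this condition is effectively a finite disjunction of systems with constants. To see this, write $\rho=\rho_1\cdots\rho_r$ as a sequence of symbols. The values of $v$ and $\rho$ are prefix-incomparable iff there are $t\in[1,r]$, distinct letters $\alpha,\beta\in\Sigma_k$, and possibly empty words $s,s',v'$ such that one of the following holds:

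- $\rho_t$ is the constant $\alpha$, and $v=\rho_1\cdots\rho_{t-1}\beta v'$;
- $\rho_t$ is a variable, $\rho_t=s\alpha s'$, and $v=\rho_1\cdots\rho_{t-1}s\beta v'$.

Suffix-incomparability is expressed symmetrically. The left side of each equation is one of $x,y,z,u,v$, whose values are already required to be factors. We use fresh auxiliary variables for each context, distinguish cases according to which of them are empty, and distribute conjunctions over disjunctions.

Let $\mathcal T$ consist of the resulting systems for all $a,b,e\in A$. We also add, for each $a\in H$, the system whose only fragment is $\varphi(1_a)$.

**Proof of (1).** Assume that $M$ does not halt. Then no letter $1_a$ with $a\in H$ occurs in $\Omega$, so its codeword does not occur in $G$.

Now suppose that $uUv$, $V$ and $Z$ are factors of $G$ for some values of the variables. Each of $x,y,z,z'$ stands between two codewords in one of these factors. Since occurrences of codewords are aligned, these values are the images under $\varphi$ of words $x_0,y_0,z_0,z'_0$. Moreover,
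$$T_a(x_0,y_0),\quad T_b(y_0,z_0),\quad T_e(z_0,z'_0)$$
are factors of $\Omega$.

By the first part of Lemma B.1(4), the words $x_0,y_0,z_0$ are blocks. Applying the whole of that item to the first two factors, we get, for some $j$,
$$x_0=B_j,\quad a=a_j,\quad y_0=B_{c_j},\quad b=a_{c_j},\quad z_0=B_{c_{c_j}}.$$
Hence $U=\widehat B_{j+1}$ and $V=\widehat B_{c_j+1}$. By the definition of the run, $U'=\widehat B_{j+2}$.

Fix an occurrence of $uUv$ in $G$. By Lemma B.1(2), its middle part $U$ is the image of a node of level $j+1$. There are two cases.

- The node is not the third child of its parent. Then the parent has level $j+2$, and an admissible context of the first kind surrounds $U$.
- The node is the third child of a node of level $l+1$. Then $c_l=j+1$, so $l\ge j+2$. The node is followed by $3_{a_l}B_l$, and $B_l$ begins with $B_{j+2}$. So an admissible context of the second kind surrounds $U$.

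For this context $(\lambda,\rho)$, one of $u,\lambda$ is a suffix of the other, and one of $v,\rho$ is a prefix of the other. Hence $\mathrm{Bad}_{a,b,e}$ fails in $G$.

**Proof of (2).** We show by induction that $\widehat B_{j+1}\in \mathrm{Fact}(W)$ for all $j\ge0$. The case $j=0$ is assumed. For the step, put $j_1=c_j$, $j_2=c_{j_1}$ and $j_3=c_{j_2}$, and choose
$$(a,b,e)=(a_j,a_{j_1},a_{j_2}),\qquad (x,y,z,z')=(\widehat B_j,\widehat B_{j_1},\widehat B_{j_2},\widehat B_{j_3}).$$
Then $U=\widehat B_{j+1}$ is a factor of $W$, and so are its prefixes $V=\widehat B_{j_1+1}$ and $Z=\widehat B_{j_2+1}$. Also $U'=\widehat B_{j+2}$.

By recurrence, $W$ has a factor $uUv$ in which $u$ and $v$ are longer than the values of both components of every admissible context. Since $\mathrm{Bad}_{a,b,e}$ fails in $W$, there is an admissible $(\lambda,\rho)$ such that $\lambda$ is a suffix of $u$ and $\rho$ is a prefix of $v$. So $\lambda U\rho$ is a factor of $W$, and hence so is $\widehat B_{j+2}$. This completes the induction.

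It follows that $\mathrm{Fact}(G)\subseteq \mathrm{Fact}(W)$. In particular, $\varphi(1_{a_j})$ occurs in $W$ for every $j$. As $W$ satisfies no system in $\mathcal T$, no label $a_j$ belongs to $H$. So $M$ does not halt. ∎
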